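\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\LP}{\mathrm{LP}}

\title{Reoptimization in stochastic bin packing:\\ from square-root to logarithmic waste}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the online bin packing problem in which $T$ items, with independent sizes drawn from a known density, must be placed in unit bins as they arrive. The waste of a policy is the space left empty in the bins it uses. For general continuous distributions, the available guarantees are of order $\sqrt T$ when $T$ is known and of order $\sqrt T\log^{3/4}T$ when it is not. We determine the optimal order for a class that contains the uniform density on $(0,b]$ for every $b<1$, and every bounded decreasing density that is not constant on $(0,1]$. The optimal expected waste is $\Theta(\log T)$ when the horizon is known, $\Theta(\sqrt T)$ when it is unknown, and $\Theta(\log T+\sqrt\Delta)$ when it is known up to an error $\Delta$. These rates are attained by a reoptimized heuristic. With a known horizon, the heuristic, the optimal dynamic programming policy, and the best packing in hindsight use numbers of bins with the same asymptotic variance and the same normal limit.

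\medskip\noindent
\textbf{MSC2020 subject classification:} Primary: 90C40, 68W27; secondary: 60C05, 60F05, 90C27.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the online stochastic bin packing problem, items of random size arrive one at a time. Each must be placed at once, and for good, in a bin of unit capacity, and the goal is to use few bins. A standard example is cutting to order, where the bins are bars of stock material and the items are the lengths that customers request. The material to be delivered does not depend on the policy, so policies differ only in the material they waste.

When there are finitely many item sizes and the horizon is known, re-solving a fluid relaxation keeps the loss relative to hindsight bounded \citep{BF20}. In knapsack problems, moving from finitely many item types to a continuum costs only a logarithm \citep{Lue98,AX20}. \citet{AKX26} recently showed what such a small loss buys. They analyze a reoptimized knapsack heuristic through its shadow prices, obtain its limiting distribution, and pass that distribution to the optimal policy by a comparison with hindsight.

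For bin packing with continuous sizes, the best general guarantee is a loss of order $\sqrt T$ \citep{LL21}. This is as large as the fluctuations of the number of bins, so it cannot identify their limit. The obstacle is that each partly filled bin is a separate resource, and the number of these resources grows with the horizon. It is therefore natural to ask whether a logarithmic loss is possible in bin packing with continuous sizes.

To see what is at stake, take the classical benchmark in which sizes are uniform on $(0,b]$ for a fixed $b<1$. Three levels of information have been studied.
First, in \emph{hindsight} the expected waste stays bounded as $T$ grows \citep{BJLMM84,CCG02}.
Second, an \emph{open-ended} policy does not know $T$. Its expected waste is at least of order $\sqrt T$ for infinitely many $T$ \citep{CCG02}, and order $\sqrt T\log^{3/4}T$ can be achieved \citep{RT93a}.
Third, a \emph{closed} policy knows $T$, and order $\sqrt T$ can be achieved \citep{LL21}. To our knowledge, no unbounded lower bound was available in this last case. We close both gaps, so that the optimal expected waste is
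\[
\Theta(1)\ \text{ in hindsight},\qquad
\Theta(\log T)\ \text{ for closed policies},\qquad
\Theta(\sqrt T)\ \text{ for open-ended policies}.
\]

The two online rates hold for every bounded decreasing density other than the uniform density on $(0,1]$. They persist when such a density is mixed with any bounded density that can be packed with negligible waste. They are also the endpoints of a single formula: if the horizon is only known to lie in $[T-\Delta,T]$, the optimal order is $\log T+\sqrt\Delta$.

We re-solve a fluid relaxation so that leftover capacity is spread over the coming arrivals, and we control its shadow prices. For the limiting distribution, we follow \citet{AKX26} and trap the optimal policy between the heuristic and a bound that holds on every sample path. Two new ingredients make this approach work for bin packing. One is an inequality showing that the shadow price of a small item is close to its size. The other is a way to recycle the empty space in many bins without letting it pile up at any one size.

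\subsection*{Organization and notation}

Section~\ref{sec:lit} discusses earlier work, and Section~\ref{sec:model} describes the model and the heuristic. Section~\ref{sec:main} defines the class of densities, states the main results, and fixes the constants. Sections~\ref{sec:robust} and~\ref{sec:fluid} treat the shadow prices and the fluid relaxation. Section~\ref{sec:stock} bounds the waste of the heuristic, Section~\ref{sec:lower} gives the lower bounds, and Section~\ref{sec:clt} turns to the limiting distribution. The proofs are in the appendices.

Monotonicity is meant in the weak sense, and conditions on densities are meant almost everywhere. We write $z_+=\max\{z,0\}$, $z_-=(-z)_+$, and $\|Y\|_2=(\E Y^2)^{1/2}$. The letter $C$ denotes a finite constant that depends only on the parameters in Definition~\ref{def:robust} and may change from line to line.

\section{Literature review}\label{sec:lit}

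The average-case analysis of bin packing began with sizes uniform on $(0,1]$, for which the expected waste in hindsight is $\Theta(\sqrt T)$ \citep{Kno81,Lue82}. For this distribution, \citet{Sho86,Sho91} showed that the optimal order for open-ended policies is $\sqrt{T\log T}$. A distribution is called \emph{perfectly packable} if its expected waste in hindsight is $o(T)$. Densities that are symmetric about $1/2$ and decreasing densities have this property \citep{Kno81,Lou84}. \citet{Lue83} studied perfect packability with dual feasible functions, which are the shadow prices used here. For arbitrary distributions, \citet{RT89} identified the limiting distribution of the number of bins in hindsight.

With finitely many sizes, the online problem is well understood. \citet{CW86} showed that bounded waste is attainable when the arrival rates lie in the interior of the cone generated by perfectly filled bins. Our main assumption is a continuous analogue of theirs. \citet{CJK06} and \citet{GR20} gave policies for integer sizes that do not use the distribution, and \citet{BF20} obtained bounded regret for a known horizon. The constants in these results depend on the set of sizes, so they do not pass to a continuum.

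For arbitrary distributions, \citet{RT93a,RT93b} place the arriving items in the positions of a model packing and lose $O(\sqrt T\log^{3/4}T)$ bins. \citet{ADKS22} use a related construction to obtain a competitive ratio of $1+\epsilon$ in polynomial time. The closest work to ours is that of \citet{LL21}. They recompute a model packing at geometrically spaced times and lose $O(\sqrt T)$ bins when $T$ is known. Their policy needs no knowledge of the distribution and no assumption on it, while ours needs both. We borrow the model packing from these papers. The main difference is that we carry its unused positions into the next optimization.

Three other ideas have earlier sources. Rounding down a basic solution of the configuration program of \citet{GG61} is a step in the algorithm of \citet{KK82}. The recursion that governs our unused positions resembles the model of \citet{DR14}, although our variables are not independent. Our lower bound localizes in time the counting argument of \citet{CCG02}.

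\section{The stochastic bin packing problem and a reoptimized heuristic}\label{sec:model}

A decision maker receives items whose sizes $X_1,X_2,\ldots$ are independent with a known density $f$ on $(0,1]$, mean $\mu$, and variance $\sigma^2$. She has an unlimited supply of unit bins and must place each item in a bin with enough room before she sees the next one. For a possibly randomized policy $\pi$, let $N_t^\pi$ be the number of nonempty bins after $t$ items, and define the \emph{waste}
\[
W_t^\pi=N_t^\pi-\sum_{s=1}^tX_s .
\]
We write $N_T^*$ and $W_T^*$ for the dynamic programming policy that minimizes $\E N_T^\pi$, and $N_T^{\off}$ and $W_T^{\off}$ for the best packing in hindsight. For every policy and on every sample path,
\begin{equation}\label{eq:sandwich}
0\le W_T^{\off}\le W_T^\pi .
\end{equation}
To model partial knowledge of the horizon, for integers $0\le\Delta\le T$ we set
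\[
V(T,\Delta)=\inf_\pi\ \max_{T-\Delta\le t\le T}\E W_t^\pi .
\]
Thus $V(T,0)=\E W_T^*$, while $V(T,T)$ corresponds to open-ended packing.

The reoptimized heuristic $\widehat\pi$ depends on constants $a$, $\tau$, $L$, and $k_0$, which we fix in Section~\ref{sec:constants}. It divides time into phases. A \emph{schedule} is a sequence of phase lengths $k_1,k_2,\ldots$, each a power of two that is at least $k_0$, such that $k_{n+1}/k_n\in\{\frac12,1,2\}$.

A phase of length $k$ uses a grid with $B=k/\tau$ cells. An item has \emph{type} $j\in\{1,\ldots,B\}$ if its size lies in $((j-1)/B,j/B]$, and $p_j$ denotes the probability of this event. A \emph{slot} of size $j$ is a portion of a bin, of volume $j/B$, that is set aside for one item. Slots in the same bin do not overlap. A \emph{configuration} is a nonzero vector $c\in\mathbb Z_+^B$ with $|c|:=\sum_jjc_j\le B$, and it describes a way to divide a bin into slots. For a demand vector $q\in\mathbb R_+^B$, the fluid relaxation is
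\begin{equation}\label{eq:LP}
\LP(q)=\min\Big\{\sum_c\lambda_c:\ \sum_c\lambda_c\,c=q,\ \lambda\ge0\Big\}.
\end{equation}

Between phases, the heuristic keeps a \emph{stock} of empty slots, each of volume at most $a$. The stock is initially empty. A phase consists of five steps.

\begin{enumerate}
\item \emph{Trim.} Round the volume of each slot in stock down to a multiple of $1/B$, and drop the slots of volume zero. Let $S(j)$ be the resulting number of slots of size $j$.
\item \emph{Activate.} For each $j$, declare $e_j=\min\{S(j),L\}$ of these slots active. The others stay in stock.
\item \emph{Reoptimize.} Find a basic optimal solution $\lambda$ of \eqref{eq:LP} for the demand $q_j=kp_j-e_j$. For each $c$, open $\lfloor\lambda_c\rfloor$ bins, divide them according to $c$, and declare their slots active.
\item \emph{Pack.} Place each arriving item of type $j$ in an empty active slot of size $j$. If there is none, open a new bin and give the item a slot of size $j$ in it. The rest of that bin is an inactive slot of size $B-j$, called a \emph{remainder}.
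\item \emph{Recycle.} At the end of the phase, return the empty active slots of size at most $aB$ to stock, and discard the remainders of size at most $4$. Sort the other empty active slots and remainders into groups indexed by $m\in\{4,8,\ldots,aB\}$. Group $aB$ receives those of size above $aB$. For $m<aB$, group $m$ receives the remainders with size in $(m,2m]$. Cut each group by the rule below, and add the pieces to stock.
\end{enumerate}

The \emph{cutting rule} for group $m$ treats its slots one at a time. Let $\ell(j)$ be the number of finished pieces of size $j$ produced so far from this group. A slot of size $h>m$ is split into pieces of sizes $i$ and $h-i$, where the integer $i\in(m/4,m/2]$ minimizes $\ell(i)+\ell(h-i)$. A piece of size at most $m$ is finished, and a larger piece is split again in the same way.

We write $\widehat N_t$ and $\widehat W_t$ for the number of nonempty bins and the waste under $\widehat\pi$. Rounding to the grid costs at most $k/B=\tau$ in each phase. The heuristic aims to keep all its other losses at this constant level, so that the waste is governed by the number of phases.

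\section{Main results}\label{sec:main}

Our assumption is stated in terms of the shadow prices of \eqref{eq:LP}. A \emph{price function} is a map $\varphi:[0,1]\to[0,1]$ such that
\[
\varphi(x)+\varphi(y)\le\varphi(x+y)\qquad\text{whenever }x+y\le1 .
\]
Such a map is increasing, and the prices of the items in any one bin sum to at most one.

\begin{definition}[Robust class of densities]\label{def:robust}
A density $f$ on $(0,1]$ belongs to the \emph{robust class} if there are $a,\varepsilon\in(0,1]$ and $1\le M<\infty$ such that
\begin{itemize}
\item $f\le M$ on $(0,1]$ and $f\ge\varepsilon$ on $(0,a]$;
\item every price function $\varphi$ satisfies
\begin{equation}\label{eq:robust}
\int_0^1\{x-\varphi(x)\}f(x)\,dx\ \ge\ \varepsilon\int_0^a\{x-\varphi(x)\}_+\,dx .
\end{equation}
\end{itemize}
\end{definition}

Informally, \eqref{eq:robust} says that the items remain perfectly packable after a small share of the small items has been removed, however that share is chosen. Proposition~\ref{prop:members} shows that the class contains all the densities mentioned in the introduction.

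\begin{theorem}[Optimal order of the waste]\label{thm:main}
Suppose that $f$ belongs to the robust class. There are constants $0<c_1<C_1<\infty$ such that, for all sufficiently large $T$ and all $0\le\Delta\le T$,
\[
c_1\big(\log T+\sqrt\Delta\big)\ \le\ V(T,\Delta)\ \le\ C_1\big(\log T+\sqrt\Delta\big).
\]
The upper bound is attained by $\widehat\pi$ with the schedule \eqref{eq:schedule} below. Moreover, there is a schedule that does not depend on any horizon and for which $\E\widehat W_t\le C_1\sqrt t$ for all $t\ge1$.
\end{theorem}

With $\Delta=0$, the theorem and \eqref{eq:sandwich} bound the regret $\E[\widehat N_T-N_T^{\off}]$ by $C_1\log T$. For sizes uniform on $(0,b]$ with $b<1$, it is known that $\E W_T^{\off}=O(1)$ \citep{BJLMM84,CCG02}. For these distributions it follows that
\[
\E\big[N_T^*-N_T^{\off}\big]=\Theta(\log T).
\]
This consequence is the only place where we rely on an earlier result about bin packing.

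\begin{theorem}[Central limit theorems]\label{thm:clt}
Suppose that $f$ belongs to the robust class, and run $\widehat\pi$ with the schedule \eqref{eq:schedule} for $\Delta=0$. If $N_T$ is any one of $\widehat N_T$, $N_T^*$, and $N_T^{\off}$, then, as $T\to\infty$,
\[
\Var[N_T]\sim\sigma^2T\qquad\text{and}\qquad\frac{N_T-\mu T}{\sqrt T}\xrightarrow{\ d\ }N(0,\sigma^2).
\]
\end{theorem}

The argument has four parts. We first use \eqref{eq:robust} to show that each reoptimization leaves only a bounded amount of space outside the slots. We then show that the stock holds a bounded number of slots of each size, on average, however many phases have passed. Next, we prove that no policy can finish many bins accurately unless it keeps much space open. Finally, we pass the normal limit to the optimal policy through \eqref{eq:sandwich}.

\subsection{Choice of constants}\label{sec:constants}

Definition~\ref{def:robust} continues to hold if $a$ or $\varepsilon$ is decreased. We therefore take both to be integer powers of two, with $a\le1/4$. Set
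\[
\kappa=1+\frac{32}{a^2},\qquad G=4e^{2M+1},
\]
and let $\tau$ be the smallest power of two such that
\begin{equation}\label{eq:tau}
\varepsilon\sqrt\tau\ \ge\ 2\kappa\log G .
\end{equation}
Finally, put
\[
L=\varepsilon\tau,\qquad k_0=\frac{4\tau}{a},\qquad\theta=\frac1{\kappa\sqrt\tau}.
\]
Then $L$ is an integer, and in every phase $aB$ is a power of two that is at least $4$. We have $kp_j\le M\tau$ for all $j$, and $kp_j\ge L$ for $j\le aB$. Since $e_j=0$ for $j>aB$, the demand in Step 3 satisfies $0\le q_j\le M\tau$.

Given $T$ and $\Delta$, let $k_*$ be the smallest power of two that is at least $\max\{k_0,\sqrt\Delta\}$. A phase that starts after $t$ items have arrived is given the length
\begin{equation}\label{eq:schedule}
k=\max\big(\{k_*\}\cup\{2^i:\ i\ge0,\ 2^{i+1}\le T-\Delta-t\}\big).
\end{equation}
The grid thus becomes coarser as the earliest possible horizon approaches.

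\section{Robust densities and their properties}\label{sec:robust}

For a price function $\varphi$, let $d(x)=x-\varphi(x)$ be the gap between size and price, and set $I(\beta)=\int_0^\beta d(x)\,dx$. The next proposition shows that this one integral controls the gap for small items. The proofs for this section are in Appendix~\ref{apx:robust}.

\begin{proposition}[Shadow prices are close to sizes]\label{prop:prices}
For every price function, $I(\beta)\ge0$ for all $\beta\in(0,1]$. Moreover, if $0<a\le\beta\le1-a$, then
\[
\int_0^ad(x)_+\,dx\le\Big(1+\frac2a\Big)I(\beta).
\]
\end{proposition}

The first assertion is the dual form of the perfect packability of uniform densities. The second makes it stable under perturbations. Since decreasing densities are mixtures of uniform ones, we obtain the following examples.

\begin{proposition}[Members of the robust class]\label{prop:members}
\leavevmode
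\begin{enumerate}
\item[(i)] Every bounded decreasing density on $(0,1]$ that is not constant is robust.
\item[(ii)] If $f_1$ is robust, $f_2$ is a bounded perfectly packable density, and $0<\alpha\le1$, then $\alpha f_1+(1-\alpha)f_2$ is robust.
\end{enumerate}
\end{proposition}

The exception in (i) is necessary, because the uniform density on $(0,1]$ has waste of order $\sqrt T$ even in hindsight.

\section{Analytical properties of the fluid relaxation}\label{sec:fluid}

From now on $f$ is robust, except in Section~\ref{sec:lower}. This section examines Step 3 in a fixed phase, with an arbitrary stock. Its proofs are in Appendix~\ref{apx:fluid}.

\begin{proposition}[Space outside the slots]\label{prop:fluid}
In the bins opened in Step 3, the total space that belongs to no slot is at most $M\tau$.
\end{proposition}

Because $\lambda$ is rounded down, the number of active slots of size $j$ falls short of the expected number of items of type $j$. It equals $kp_j-r_j$, where
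\[
r_j=\sum_c\big(\lambda_c-\lfloor\lambda_c\rfloor\big)c_j\in[0,M\tau].
\]
We need a bound on the total shortfall. We also need a sharper bound for nearly full-size items, whose remainders can only be used by very small items.

\begin{lemma}[Shortfall bounds]\label{lem:shortfall}
For every integer $0\le h<B/2$,
\[
\sum_{j=1}^Br_j\le(M+1)\sqrt\tau\,B\qquad\text{and}\qquad\sum_{j=B-h}^Br_j\le2h+1 .
\]
\end{lemma}

\section{Non-asymptotic bounds on the stock of empty slots}\label{sec:stock}

Let $Z_n(j)$ be the number of slots of size $j$ in stock at the end of phase $n$, and use the subscript $n$ for the other quantities of that phase. A phase can absorb $L=\varepsilon\tau$ old slots of each size. We show that it typically creates only $O(\sqrt\tau)$ new ones. The proofs for this section are in Appendix~\ref{apx:stock}.

\begin{lemma}[Even cutting]\label{lem:cut}
If group $m$ contains $H$ slots, then the cutting rule produces pieces with sizes in $(m/4,m]$, and at most $1+16H/(am)$ pieces of any one size.
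\end{lemma}

\begin{lemma}[One-phase recursion]\label{lem:onephase}
There are random variables $Y_n(j)$, determined by the items of phase $n$ alone, such that
\begin{equation}\label{eq:recursion}
Z_n(j)\le\big(S_n(j)-L\big)_++Y_n(j),\qquad1\le j\le aB_n,
\end{equation}
and, for every $J\subseteq\{1,\ldots,aB_n\}$,
\begin{equation}\label{eq:Ymgf}
\E\exp\Big(\theta\sum_{j\in J}Y_n(j)\Big)\le(G/2)^{|J|}.
\end{equation}
\end{lemma}

When the grid is halved, two sizes merge into one. A backlog can then double from one phase to the next, while only $L$ slots are removed. For this reason a bound on the stock of each size separately does not propagate. A joint exponential bound does.

\begin{proposition}[Joint exponential bound for the stock]\label{prop:stock}
For every schedule, every $n$, and every $J\subseteq\{1,\ldots,aB_n\}$,
\[
\E\exp\Big(\theta\sum_{j\in J}Z_n(j)\Big)\le G^{|J|}.
\]
\end{proposition}

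Together with Proposition~\ref{prop:fluid}, this shows that each completed phase loses only a constant amount of space.

\begin{proposition}[Waste of the reoptimized heuristic]\label{prop:waste}
For every schedule, if exactly $n$ phases have been completed after $t$ items, then
\[
\|\widehat W_t\|_2\le C\,(n+k_{n+1}).
\]
\end{proposition}

\section{Lower bounds for arbitrary policies}\label{sec:lower}

This section assumes only that $f\le M$. An item is likely to fill some bin almost exactly only if many bins have room for it, and that room counts as waste at the time. The next lemma quantifies this trade-off. Given a horizon $T$, say that a bin is \emph{finished} in period $t$ if item $t$ is the last of the $T$ items that it receives.

\begin{lemma}[Space left in finished bins]\label{lem:lower}
Fix any policy. Let $\mathcal T\subseteq\{1,\ldots,T\}$ be a block of $\ell$ consecutive periods that is followed by at most $\mu\ell/4$ further periods. Suppose that $\E W_{t-1}\le w$ for all $t\in\mathcal T$. Then the expected total empty space, at time $T$, in the bins finished during $\mathcal T$ is at least
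\[
\frac{c_0\,\ell}{1+w},\qquad\text{where }c_0=\frac{\mu^3}{64M^2}.
\]
\end{lemma}

Applied to the last $\Delta$ periods, the lemma gives the term $\sqrt\Delta$. Applied to blocks of geometrically decreasing length, it gives the term $\log T$. Both lower bounds therefore hold for every bounded density. Appendix~\ref{apx:lower} contains the proof of the lemma and completes the proof of Theorem~\ref{thm:main}.

\section{Distributional equivalence of the reoptimized heuristic}\label{sec:clt}

By Theorem~\ref{thm:main} and \eqref{eq:sandwich}, the three bin counts in Theorem~\ref{thm:clt} lie within $O(\log T)$ of the total size in $L^1$. This settles their limiting distribution. The variance of the optimal policy needs an additional estimate. As in \citet{AKX26}, we obtain it from bounded differences of the value function along the Doob martingale.

\begin{lemma}[Concentration of the optimal policy]\label{lem:azuma}
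For every size distribution and every $z>0$,
\[
\Prob\big(|N_T^*-\E N_T^*|\ge z\big)\le2e^{-2z^2/T}.
\]
\end{lemma}

Appendix~\ref{apx:clt} proves this lemma and Theorem~\ref{thm:clt}.

\section{Closing remarks}

For robust densities, making decisions online costs only a logarithmic amount of space. The square-root waste of open-ended packing comes from not knowing when the items will stop. In particular, the optimal expected waste is negligible on the scale of the central limit theorem exactly when the uncertainty $\Delta$ about the horizon is $o(T)$.

The analysis has limits. The heuristic uses the density, its constants are large, and we make no claim about the time needed to solve \eqref{eq:LP}. The upper bounds do not cover the uniform density on $(0,1]$, densities that vanish near zero, or distributions with linear waste. We also do not know whether $\E W_T^*/\log T$ converges.

\appendix

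\section{Proofs of the results in Section~\ref{sec:robust}}\label{apx:robust}

\begin{proof}[Proof of Proposition~\ref{prop:prices}]
The function $d$ is bounded, measurable, and subadditive, and $d(1)\ge0$. Integrating $d(s)\le d(x)+d(s-x)$ over $x\in(0,s)$ gives
\begin{equation}\label{eq:sd}
s\,d(s)\le2I(s),\qquad0<s\le1 .
\end{equation}
The map $s\mapsto I(s)/s^2$ is locally Lipschitz on $(0,1]$. Its derivative is $\{s\,d(s)-2I(s)\}/s^3\le0$ almost everywhere, so the map is decreasing. Since $I(1)\ge d(1)/2\ge0$, the first assertion follows.

Suppose next that $a\le\beta\le1/2$. For $s\in[\beta,1]$, \eqref{eq:sd} and the monotonicity just proved give
\[
d(s)\le\frac{2I(s)}s\le\frac{2sI(\beta)}{\beta^2}\le\frac{2I(\beta)}{\beta^2}.
\]
If $x\le\beta$, then $1-x\ge\beta$, and hence $d(x)\ge d(1)-d(1-x)\ge-2I(\beta)/\beta^2$. Therefore
\[
\int_0^ad_+\le\int_0^\beta d_+=I(\beta)+\int_0^\beta d_-\le\Big(1+\frac2\beta\Big)I(\beta)\le\Big(1+\frac2a\Big)I(\beta).
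\]
Finally, if $1/2<\beta\le1-a$, then
\[
I(\beta)-I(1-\beta)=\frac12\int_{1-\beta}^\beta\{d(x)+d(1-x)\}\,dx\ge0,
\]
and the previous case applies to $1-\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:members}]
(i) There is a finite measure $\nu$ on $(0,1]$ such that $f(x)=\nu([x,1])$ almost everywhere. Since $f$ is not constant, $\nu$ is not concentrated at $1$. We can therefore choose $a\in(0,1/2)$ with $\gamma:=\nu([a,1-a])>0$. Then $f\ge\gamma$ on $(0,a]$. By Fubini's theorem and Proposition~\ref{prop:prices},
\[
\int_0^1d(x)f(x)\,dx=\int I(\beta)\,\nu(d\beta)\ge\frac{\gamma}{1+2/a}\int_0^ad(x)_+\,dx .
\]
Definition~\ref{def:robust} thus holds with $\varepsilon=\min\{1,\gamma/(1+2/a)\}$.

(ii) For any price function, $N_T^{\off}\ge\sum_{t\le T}\varphi(X_t)$, so that $W_T^{\off}\ge-\sum_{t\le T}d(X_t)$. Take expectations under $f_2$, divide by $T$, and let $T\to\infty$. This gives $\int d(x)f_2(x)\,dx\ge0$. The mixture therefore satisfies Definition~\ref{def:robust} with the same $a$ as $f_1$ and with $\alpha\varepsilon$ in place of $\varepsilon$.
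\end{proof}

\section{Proofs of the results in Section~\ref{sec:fluid}}\label{apx:fluid}

\begin{proof}[Proof of Proposition~\ref{prop:fluid}]
The program \eqref{eq:LP} is feasible, since every unit vector is a configuration. By duality, there is $y\in\mathbb R^B$ such that $\LP(q)=\sum_jq_jy_j$ and $\sum_jc_jy_j\le1$ for every configuration $c$. For $0\le i\le B$, define
\[
\bar y(i)=\max\Big\{\sum_jc_jy_j:\ c\in\mathbb Z_+^B,\ |c|\le i\Big\},
\]
where $c=0$ is allowed. Then $\bar y$ is increasing and superadditive, $\bar y(0)=0$, $\bar y(B)\le1$, and $\bar y(j)\ge y_j$. Hence $\varphi(x)=\bar y(\lfloor Bx\rfloor)$ is a price function. In the interior of cell $j$, it satisfies $d(x)\le j/B-\bar y(j-1)$.

Let $g$ be equal to $e_j/\tau$ on cell $j$. Then $0\le g\le\varepsilon\mathbf 1_{(0,a]}\le f$, and the integral of $k(f-g)$ over cell $j$ is $q_j$. By \eqref{eq:robust},
\[
\int_0^1d(x)g(x)\,dx\le\varepsilon\int_0^ad(x)_+\,dx\le\int_0^1d(x)f(x)\,dx .
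\]
It follows that
\[
0\le k\int_0^1d(x)\{f(x)-g(x)\}\,dx\le\sum_jq_j\Big\{\frac jB-\bar y(j-1)\Big\}.
\]
Using $0\le q_j\le M\tau$, we obtain
\[
\LP(q)\le\sum_jq_j\bar y(j)\le\sum_jq_j\frac jB+\sum_jq_j\{\bar y(j)-\bar y(j-1)\}\le\sum_jq_j\frac jB+M\tau .
\]
The space outside the slots is therefore
\[
\sum_c\lfloor\lambda_c\rfloor\Big(1-\frac{|c|}B\Big)\le\sum_c\lambda_c\Big(1-\frac{|c|}B\Big)=\LP(q)-\sum_jq_j\frac jB\le M\tau .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shortfall}]
Since $\lambda$ is basic, the configurations in its support are linearly independent. There are at most $B$ of them, so $\sum_jr_j\,j/B\le B$. The types $j>B/\sqrt\tau$ thus contribute at most $\sqrt\tau\,B$ to $\sum_jr_j$. There are at most $B/\sqrt\tau$ other types, and each contributes at most $M\tau$. This proves the first bound.

For the second, consider a configuration that has a slot of size at least $B-h>B/2$. It has exactly one such slot, and its other slots have size at most $h$. It is therefore supported on the $2h+1$ coordinates $\{1,\ldots,h\}\cup\{B-h,\ldots,B\}$. By linear independence, the support of $\lambda$ contains at most $2h+1$ such configurations. Each contributes less than one to $\sum_{j\ge B-h}r_j$.
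\end{proof}

\section{Proofs of the results in Section~\ref{sec:stock}}\label{apx:stock}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
When a slot of size $h>m$ is split, we have $m/4<i\le m/2<h-i$. All finished pieces therefore have sizes in $(m/4,m]$. Every slot in the group has size at most $m/a$, so there are at most $4H/a$ finished pieces in total.

At any split, the $m/4$ candidate pairs $\{i,h-i\}$ are disjoint. The chosen pair thus satisfies
\[
\ell(i)+\ell(h-i)\le\frac{4H/a}{m/4}=\frac{16H}{am}.
\]
A count $\ell(j)$ is increased only when it is at most $16H/(am)$, and then only by one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:onephase}]
We drop the subscript $n$. Let $A_i$ be the number of items of type $i$ in the phase, and put $D_i=|A_i-kp_i|$. There are $kp_i-r_i$ active slots of size $i$. Hence type $i$ either leaves at most $D_i$ active slots empty, or creates at most $D_i+r_i$ remainders, but not both.

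Let $\Gamma_m$ be the set of types that can feed group $m$. That is, $\Gamma_{aB}=\{1,\ldots,B\}$, and $\Gamma_m=\{i:m<B-i\le2m\}$ for $m<aB$. Then $|\Gamma_m|\le m/a$, and each type belongs to at most two of these sets. By Lemma~\ref{lem:shortfall},
\[
\sum_{i\in\Gamma_m}r_i\le\frac{(M+1)\sqrt\tau\,m}{a}.
\]
For $m=aB$, this is the first bound of that lemma. For $m<aB$, it follows from the second bound with $h=2m\le B/4$, because $4m+1\le8m\le(M+1)\sqrt\tau\,m/a$. Group $m$ therefore contains at most $\sum_{i\in\Gamma_m}D_i+(M+1)\sqrt\tau\,m/a$ slots.

At the end of the phase, the stock of size $j$ consists of the $(S(j)-L)_+$ slots that were not activated, at most $D_j$ returned slots, and the pieces produced by cutting. By Lemma~\ref{lem:cut}, \eqref{eq:recursion} holds with
\[
Y(j)=D_j+\sum_{m:\ m/4<j\le m}\Big\{1+\frac{16(M+1)\sqrt\tau}{a^2}+\frac{16}{am}\sum_{i\in\Gamma_m}D_i\Big\}.
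\]
This variable depends only on the items of the phase. The outer sum has at most two terms, since $m$ is a power of two.

Now fix $J$. Summing over $j\in J$ and using $2\le(M+1)\sqrt\tau$, we find
\begin{equation}\label{eq:Ysum}
\sum_{j\in J}Y(j)\le\kappa(M+1)\sqrt\tau\,|J|+\sum_{i=1}^Bw_iD_i,
\end{equation}
where
\[
w_i=\mathbf 1_J(i)+\frac{16}a\sum_{m:\ i\in\Gamma_m}\frac{|J\cap(m/4,m]|}{m}.
\]
These weights satisfy $0\le w_i\le1+32/a\le\kappa$ and
\[
\sum_iw_i\le|J|+\frac{16}{a^2}\sum_m|J\cap(m/4,m]|\le\kappa|J| .
\]
The polytope $\{v\in[0,1]^B:\sum_iv_i\le|J|\}$ has integral vertices. Hence $w/\kappa$ is a convex combination of indicator vectors of sets $J'$ with $|J'|\le|J|$.

Fix such a set $J'$ and signs $s_i\in\{-1,1\}$, and put $u=1/\sqrt\tau\le1$. The vector $(A_i)$ is multinomial. The inequalities $1+z\le e^z$ and $e^z-1-z\le z^2$, the latter for $|z|\le1$, then give
\[
\E\exp\Big(u\sum_{i\in J'}s_i(A_i-kp_i)\Big)\le\exp\Big(k\sum_{i\in J'}p_i\,(e^{us_i}-1-us_i)\Big)\le e^{M|J'|}.
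\]
Summing over the signs yields $\E\exp(u\sum_{i\in J'}D_i)\le(2e^M)^{|J'|}$. Since $\theta=u/\kappa$, convexity of the exponential implies
\[
\E\exp\Big(\theta\sum_iw_iD_i\Big)\le(2e^M)^{|J|}.
\]
Together with \eqref{eq:Ysum}, this bounds the left side of \eqref{eq:Ymgf} by $(2e^{2M+1})^{|J|}=(G/2)^{|J|}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stock}]
We argue by induction on $n$. Since $B_n/B_{n-1}\in\{\frac12,1,2\}$, trimming sends at most two old sizes to each new size, and each old size to at most one new size. The induction hypothesis therefore gives
\[
\E\exp\Big(\theta\sum_{j\in J'}S_n(j)\Big)\le G^{2|J'|}\qquad\text{for every }J'\subseteq J .
\]
For $n=1$, this bound holds because the stock is empty.

We now use $e^{\theta(s-L)_+}\le1+e^{-\theta L}e^{\theta s}$ and expand the product over $j\in J$. This gives
\[
\E\exp\Big(\theta\sum_{j\in J}(S_n(j)-L)_+\Big)\le\sum_{J'\subseteq J}\big(e^{-\theta L}G^2\big)^{|J'|}\le2^{|J|},
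\]
because $\theta L=\varepsilon\sqrt\tau/\kappa\ge2\log G$ by \eqref{eq:tau}. The vector $S_n$ is determined by the earlier phases, so it is independent of $Y_n$. Combining the last display with \eqref{eq:recursion} and \eqref{eq:Ymgf} completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:waste}]
Let $U_i=\sum_jZ_i(j)$ be the number of slots in stock at the end of phase $i$. Proposition~\ref{prop:stock} for singletons and the inequality $z^2\le2e^z$, valid for $z\ge0$, give $\|Z_i(j)\|_2\le\sqrt{2G}/\theta$. Hence $\|U_i\|_2\le CB_i$.

Consider all bins opened by the end of phase $n$, including any that are still empty. Every part of their unused space is of one of five kinds.
\begin{itemize}
\item Space between an item and its slot. This is at most $k_i/B_i=\tau$ in phase $i$.
\item Space outside the slots in Step 3. This is at most $M\tau$ per phase, by Proposition~\ref{prop:fluid}.
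\item Discarded remainders. Their volume is at most $4k_i/B_i=4\tau$ in phase $i$.
\item Space lost by trimming. This is at most $U_i/B_i$ at the start of phase $i+1$.
\item The current stock, whose volume is at most $U_n$.
\end{itemize}
After phase $n$, each item raises the waste by at most one, and fewer than $k_{n+1}$ items have arrived. Thus
\[
0\le\widehat W_t\le(M+5)\tau n+\sum_{i<n}\frac{U_i}{B_i}+U_n+k_{n+1},
\]
with $U_0=0$. The claim follows from Minkowski's inequality and $B_n\le2k_{n+1}$.
\end{proof}

\section{Proofs of the results in Section~\ref{sec:lower}}\label{apx:lower}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
At least $\sum_{t\in\mathcal T}X_t$ bins receive an item during $\mathcal T$. At most $\mu\ell/4$ of them receive another item later. The expected number of bins finished during $\mathcal T$ is therefore at least $3\mu\ell/4$.

Set $\eta=\mu/(4M)<1$ and $\delta=\eta/(1+w/\eta)$. Call period $t$ \emph{small} if $X_t\le\eta$. This has probability at most $M\eta=\mu/4$. Call period $t$ \emph{tight} if $X_t>\eta$ and $X_t\in[\rho-\delta,\rho]$, where $\rho$ is the free space of some bin, possibly an empty one, just before period $t$. Only values $\rho>\eta$ matter, and there are at most $1+W_{t-1}/\eta$ of them. Since $X_t$ is independent of the past, period $t$ is tight with probability at most $M\delta(1+w/\eta)=\mu/4$.

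At most one bin is finished in each period. If that period is neither small nor tight, the bin ends with free space above $\delta$. The expected number of such bins is at least
\[
\frac{3\mu\ell}4-\frac{\mu\ell}4-\frac{\mu\ell}4=\frac{\mu\ell}4 .
\]
Since $\delta\ge\eta^2/(1+w)$ and $\mu\eta^2/4=c_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Upper bounds.} We first check that \eqref{eq:schedule} defines a schedule. Write $R=T-\Delta-t$ at the start of a phase. If its length $k$ exceeds $k_*$, then $2k\le R<4k$. The phase ends with $k\le R<3k$, so the next length is $k$ or $k/2$. Each length above $k_*$ is used at most twice, and all these phases end before period $T-\Delta$. Once a phase has length $k_*$, we have $R<4k_*$, and all later phases have length $k_*$.

Hence, for $T-\Delta\le t\le T$, the number $n$ of completed phases satisfies
\[
n\le2\log_2T+4+\frac\Delta{k_*}\qquad\text{and}\qquad k_{n+1}=k_* .
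\]
Since $\sqrt\Delta\le k_*\le2\max\{k_0,\sqrt\Delta\}$, Proposition~\ref{prop:waste} gives
\begin{equation}\label{eq:L2}
\|\widehat W_t\|_2\le C\big(\log T+\sqrt\Delta\big),\qquad T-\Delta\le t\le T,\quad T\ge2 .
\end{equation}

For the last assertion of the theorem, use each length $k\in\{k_0,2k_0,4k_0,\ldots\}$ exactly $k$ times, in increasing order. Suppose that period $t+1$ lies in a phase of length $k$. Then at most $2k$ phases have been completed, and either $k=k_0$ or $t\ge k^2/4$. Proposition~\ref{prop:waste} now gives $\E\widehat W_t\le C\sqrt t$.

\smallskip
\emph{Lower bounds.} Fix a policy and let $w=\max_{T-\Delta\le t\le T}\E W_t$. If $\Delta\ge1$, Lemma~\ref{lem:lower} for the last $\Delta$ periods gives $w\ge c_0\Delta/(1+w)$. Therefore
\begin{equation}\label{eq:sqrt}
1+w\ge\sqrt{c_0\Delta}.
\end{equation}

It remains to show that $\E W_T$ is at least of order $\log T$. We may assume that $1+\E W_T\le\sqrt T$. Let $Q=\lceil4/\mu\rceil+1$, so that $Q\ge5$. For each integer $i$ with $\sqrt T\le Q^i\le T/Q$, consider the block
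\[
\mathcal T_i=\{t:\ T-Q^{i+1}<t\le T-Q^i\}.
\]
It has length $\ell=(Q-1)Q^i$ and is followed by $Q^i\le\mu\ell/4$ periods. The number of nonempty bins never decreases, so for $t\in\mathcal T_i$,
\[
W_{t-1}\le W_T+\sum_{s=t}^TX_s\le W_T+Q^{i+1}.
\]
Hence $1+\E W_{t-1}\le(Q+1)Q^i$. By Lemma~\ref{lem:lower}, the bins finished during $\mathcal T_i$ contribute at least $c_0(Q-1)/(Q+1)\ge c_0/2$ to $\E W_T$. The blocks are disjoint, and there are at least $\log T/(2\log Q)-2$ of them. Thus
\[
w\ge\E W_T\ge\frac{c_0}2\Big(\frac{\log T}{2\log Q}-2\Big).
\]
For large $T$ this also gives $w\ge1$, and then \eqref{eq:sqrt} yields $w\ge\frac12\sqrt{c_0\Delta}$. Averaging the two bounds completes the proof.
\end{proof}

\section{Proofs of the results in Section~\ref{sec:clt}}\label{apx:clt}

\begin{proof}[Proof of Lemma~\ref{lem:azuma}]
Let $s$ be the list of loads of the nonempty bins, and let $v_k(s)$ be the minimal expected final number of nonempty bins when $k$ items remain. Then $v_0(s)$ is the length of $s$, and
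\[
v_k(s)=\E\Big[\min_{s'}v_{k-1}(s')\Big],
\]
where $s'$ ranges over the finitely many states obtained by placing the next item. Whatever the size of that item,
\[
v_{k-1}(s)\le\min_{s'}v_{k-1}(s')\le v_{k-1}(s)+1 .
\]
For the left inequality, a policy started from $s$ can imitate any policy started from $s'$ by pretending that the item is present. For the right inequality, one can put the item in a new bin and never use that bin again.

Let $s_t$ be the state of the optimal policy after $t$ items. Then $v_{T-t}(s_t)$, for $0\le t\le T$, is the Doob martingale of $N_T^*$. Given the past, each of its increments lies in an interval of length one. The Azuma--Hoeffding inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
In each of the three cases,
\[
\frac{N_T-\mu T}{\sqrt T}=\frac1{\sqrt T}\sum_{t=1}^T(X_t-\mu)+\frac{W_T}{\sqrt T}.
\]
By \eqref{eq:sandwich}, the optimality of the dynamic programming policy, and \eqref{eq:L2},
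\[
0\le\E W_T^{\off}\le\E W_T^*\le\E\widehat W_T\le C\log T .
\]
The last term of the decomposition thus tends to zero in $L^1$. The three normal limits follow from the classical central limit theorem and Slutsky's theorem.

For the heuristic and the hindsight packing, $\|W_T^{\off}\|_2\le\|\widehat W_T\|_2\le C\log T$. The last term then also tends to zero in $L^2$, which gives their variance asymptotics.

For the optimal policy, $\E N_T^*=\mu T+O(\log T)$, so $(N_T^*-\E N_T^*)/\sqrt T$ converges in distribution to $N(0,\sigma^2)$. By Lemma~\ref{lem:azuma}, the squares of these variables are uniformly integrable. Hence $\Var[N_T^*]/T\to\sigma^2$.
\end{proof}

\end{document}
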